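\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Completely Positive Entropy and Bernoullicity over Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that faithful algebraic actions with completely positive entropy are Bernoulli for a large class of amenable groups, whose group rings are typically not Noetherian. The class contains the finitely generated torsion-free metabelian groups, the free solvable groups and the iterated wreath products of $\Z$. For an infinite finitely generated metabelian group, the implication holds if and only if the group is virtually torsion-free. The proof rests on the dimension-free bound for the covering radius of a stable lattice.
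\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines, for a large class of amenable groups, exactly which algebraic actions are Bernoulli shifts. An \emph{algebraic action} of a countable group $G$ is an action by continuous automorphisms of a compact metrizable abelian group $X$, equipped with its Haar measure $m_X$. Equivalently, $X$ is the Pontryagin dual of a countable $\Z(G)$-module. The action is \emph{Bernoulli} if it is measurably isomorphic to a shift $G\actson (B^G,\beta^{\otimes G})$. For amenable $G$, a necessary condition for this is \emph{completely positive entropy} (CPE): every nontrivial factor has positive entropy.

For $G=\Z$ the condition is sufficient, by work of Katznelson \cite{Katz}, Lind \cite{Lind74,Lind77} and Miles--Thomas \cite{MT}. Rudolph--Schmidt \cite{RS} proved that it is sufficient for $G=\Z^d$. Whether it is sufficient for other amenable groups is asked by Hayes \cite{Hayes} and by Li--Liu \cite{LiLiu}. These two papers, and that of Lind--Schmidt \cite{LS}, treat the \emph{principal} actions on the dual $X_f$ of $\Z(G)/\Z(G)f$. They assume that one coefficient of $f$ dominates the others and sits at an extreme point for an invariant order. Then $f$ has an inverse in $\ell^1(G)$ or $\ell^2(G)$, and convolving with it gives a map from a Bernoulli shift. A general CPE action offers no such map. Our main result makes no assumption on the module.

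\begin{thm}\label{T:main}
Let $G$ be a countably infinite group. Suppose that a finite index subgroup $H$ has an ascending, possibly transfinite, series
\[H_0\triangleleft H_1\triangleleft\cdots\triangleleft H_\alpha=H\]
with $H_0$ torsion-free abelian, $H_{\beta+1}/H_\beta\cong\Z$ for all $\beta<\alpha$, and unions at limit ordinals. Then a faithful algebraic action of $G$ is Bernoulli if and only if it has completely positive entropy.
\end{thm}

Besides the virtually polycyclic groups, this covers $BS(1,n)$, $\Z\wr\Z$, all iterated wreath products of $\Z$, and the free solvable groups of every derived length. Within the metabelian groups it cannot be improved.

\begin{thm}\label{T:metabelian}
Let $G$ be an infinite, finitely generated group which is metabelian, or more generally abelian-by-polycyclic. Then every faithful CPE algebraic action of $G$ is Bernoulli if and only if $G$ is virtually torsion-free.
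\end{thm}

Theorem \ref{T:main} is deduced from a criterion valid for all torsion-free elementary amenable groups. Say that an amenable group $G$ has \emph{discrete entropy} if $\Z(G)$ is a domain and, for each nonzero $f\in\Z(G)$, the entropies of the subquotients of $\Z(G)/\Z(G)f$ do not accumulate at $0$. Asking for this uniformly in $f$ would be Lehmer's problem already when $G=\Z$. We only need it for one $f$ at a time, and we prove it for the groups $H$ in Theorem \ref{T:main}.

\begin{thm}\label{T:criterion}
Let $G$ be a countably infinite group with a finite index subgroup which is torsion-free, elementary amenable, and has discrete entropy. Then every faithful CPE algebraic action of $G$ is Bernoulli.
\end{thm}

The method also applies to principal actions of arbitrary left-orderable amenable groups, which is the amenable setting of \cite{Hayes}. No growth condition, dominant coefficient or inverse is needed.

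\begin{thm}\label{T:orderable}
Let $G$ be a countably infinite, left-orderable, amenable group, and let $f\in\Z(G)$ have relatively prime coefficients. Suppose that some homomorphism $\ip{\supp f}\to\Z$ attains its maximum over $\supp f$ at exactly one point. Then $G\actson(X_f,m_{X_f})$ is Bernoulli if and only if it has completely positive entropy.
\end{thm}

As in \cite{RS}, we verify a form of Shields' almost block independence \cite{Shields}: pieces of orbits can be glued together with small average error. The commutative algebra used in \cite{RS} is not available here. We regard the relations of the module which are supported in a finite set as a Euclidean lattice. By a theorem of Regev--Stephens-Davidowitz \cite{RSD}, together with the solution of the slicing problem by Klartag--Lehec \cite{KL}, gluing can only be obstructed by a sublattice of relations whose slopes are bounded. An entropy count then shows that such an obstruction would produce nonzero submodules of arbitrarily small entropy.

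The paper is organized as follows. Section \ref{S:background} collects background on entropy, Ornstein theory and lattices. Section \ref{S:proof} proves Theorems \ref{T:criterion} and \ref{T:main}; its core is Lemma \ref{L:core}. Section \ref{S:applications} gives examples and proves Theorems \ref{T:orderable} and \ref{T:metabelian}. Section \ref{S:closing} says what remains open. Appendix \ref{S:Kummer} contains the one arithmetic argument we need.

\subsection{Conventions and Notation}
Acting groups are countable and amenable, and modules are countable left modules. The dual of a $\Z(G)$-module $M$ is $\widehat M=\operatorname{Hom}(M,\T)$, where $\T=\R/\Z$, with $(gx)(a)=x(g^{-1}a)$. We write $h_G(M)$ or $h(M)$ for the topological entropy of $G\actson\widehat M$. We call $M$ \emph{positive} if each nonzero submodule has positive entropy. Shannon entropy is denoted by $\mathrm H$.

A nonempty finite set $T\subseteq G$ is \emph{$(K,\delta)$-invariant} if $|TK\setminus T|\le\delta|T|$. Limits over finite sets are taken as they become more and more invariant. Intervals are intervals of integers, and $t^I=\{t^j:j\in I\}$. If $G=N\rtimes\ip t$, we use repeatedly that $Ft^I$ is $(K,\delta)$-invariant as soon as $|I|$ is large in terms of $(K,\delta)$, and $F\subseteq N$ is sufficiently invariant in terms of $K,\delta$ and $I$.

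If $\Z(G)$ is a domain, then by amenability it is an Ore domain \cite{Tamari}. The \emph{rank} of a module is then its dimension after tensoring with the division ring of fractions, and \emph{torsion} means rank zero. Finitely generated torsion-free modules embed in free modules.

\section{Background results}\label{S:background}

\begin{thm}\label{T:entropy}
Let $M$ be a $\Z(G)$-module.
\begin{enumerate}[(i)]
\item \emph{(Peters' formula \cite{Peters,LiThom})} We have
$h(M)=\sup_E\lim_F|F|^{-1}\log\big|\sum_{g\in F}gE\big|$,
where $E$ ranges over the finite subsets of $M$ containing $0$.
\item \emph{\cite{Li}} If $M'\le M$, then $h(M)=h(M')+h(M/M')$.
\item \emph{\cite{ChungLi}} The entropy of $m_{\widehat M}$ equals $h(M)$, and the action is CPE if and only if $M$ is positive.
\item \emph{\cite{ChungLi}} If $\Z(G)$ is a domain, then finitely generated torsion modules have finite entropy.
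\end{enumerate}
\end{thm}

We record some standard consequences of (i). Entropy is the supremum of the entropies of the finitely generated submodules. It is enough to take $E$ inside a subgroup which generates $M$ as a module. If $H\le G$ and $P$ is a $\Z(H)$-module, then cutting $F$ along the cosets of $H$ gives $h_G(\Z(G)\otimes_{\Z(H)}P)=h_H(P)$. In particular $h_G(\Z(G)P)\le h_H(P)$ for a $\Z(H)$-submodule $P\le M$, so a positive module remains positive over every subgroup.

\begin{lem}\label{L:increments}
Let $G=N\rtimes\ip t$, and let the $\Z(G)$-module $Q$ be generated by a $\Z(N)$-submodule $Q_1$ with $h_N(Q_1)<\infty$. Put $Q_n=\sum_{0\le j<n}t^jQ_1$. Then $h_G(Q)=\lim_n h_N(Q_{n+1}/Q_n)$.
\end{lem}

\begin{proof}
The submodules $C_n=\{c\in Q_1:t^nc\in Q_n\}$ increase, and $Q_{n+1}/Q_n$ is $Q_1/C_n$ twisted by an automorphism of $N$. So the limit exists and equals $h_N(Q_1/C)$, where $C=\bigcup_nC_n$. Let $E\subseteq Q_1$ be finite, and consider $S=\sum_{g\in Ft^{[0,n)}}gE$ with $F\subseteq N$. Since $S=\sum_{\nu\in F}\nu\big(\sum_{j<n}t^jE\big)$, Peters' formula gives $h_G(Q)\le\lim_n h_N(Q_n)/n=h_N(Q_1/C)$.

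On the other hand, $S=\sum_{j<n}t^jS_j$ with $S_j=\sum_{\nu\in t^{-j}Ft^j}\nu E$. Choose representatives for $S_j$ modulo $C$. Different choices of one representative for each $j$ give different elements of $S$, as one sees from the largest $j$ at which they differ. Hence $h_G(Q)\ge h_N(Q_1/C)$.
\end{proof}

We use the following parts of Ornstein theory. For invariant measures on $B^G$ with $B$ finite, $\bar d$ denotes the infimum, over invariant joinings, of the probability of disagreement at the identity.

\begin{thm}[Ornstein--Weiss \cite{OW}]\label{T:OW}
Let $G$ be infinite and $B$ finite.
\begin{enumerate}[(i)]
\item The measures on $B^G$ which are factors of Bernoulli shifts form a $\bar d$-closed set. Nontrivial factors of Bernoulli shifts have positive entropy.
\item An essentially free action which is generated by an increasing sequence of factors of Bernoulli shifts is Bernoulli.
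\item If $\mu$ on $B^G$ is Bernoulli, and ergodic measures $\mu_j$ converge to $\mu$ both weak$^*$ and in entropy, then $\bar d(\mu_j,\mu)\to0$.
\item For each $(K,\delta)$, some factor of a Bernoulli shift is a random family of disjoint tiles in $G$ which covers the identity with probability at least $1-\delta$. The tiles are left translates of finitely many $(K,\delta)$-invariant sets.
\end{enumerate}
\end{thm}

A \emph{lattice} $\Lambda$ is a discrete subgroup of a Euclidean space. Its covolume $\det\Lambda$, its dual and its covering radius are taken inside its real span, and $\det\{0\}=1$. It is \emph{stable} if $\det\Lambda=1$ and every sublattice has covolume at least $1$.

\begin{thm}[\cite{RSD,KL}]\label{T:covering}
There is an absolute constant $C$ such that every stable lattice of rank $n$ has covering radius at most $C\sqrt n$.
\end{thm}

Indeed, \cite[Section 6]{RSD} bounds this covering radius by a constant times $\sqrt n$ times the largest isotropic constant of a convex body of dimension at most $n$. By \cite{KL}, isotropic constants are bounded. It is essential for us that there is no factor $\log n$, because we have no control on the size of F\o lner sets.

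For $\lambda>0$, call $\Lambda$ \emph{$\lambda$-bounded} if $\det\Lambda\le\lambda^{\rk\Lambda-\rk\Gamma}\det\Gamma$ for all $\Gamma\le\Lambda$. This property persists when $\lambda$ is increased, and $\Z v$ is $\|v\|$-bounded.

\begin{lem}\label{L:lattice}
\begin{enumerate}[(i)]
\item A sum of $\lambda$-bounded sublattices of $\Z^n$ is $\lambda$-bounded.
\item A $\lambda$-bounded lattice $\Lambda$ has covering radius at most $C\lambda\sqrt{\rk\Lambda}$.
\item Each $\Gamma\le\Z^n$ has a $\lambda$-bounded sublattice $\Lambda$ with the following property. Every homomorphism $\Gamma\to\T$ which vanishes on $\Lambda$ has the form $w\mapsto\ip{u,w}+\Z$ with $u\in\R^n$ and $\|u\|\le C\sqrt n/\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Phi(\Gamma)=\lambda^{-\rk\Gamma}\det\Gamma$. Then $\Lambda$ is $\lambda$-bounded exactly when it minimizes $\Phi$ among its sublattices.

(i): Since orthogonal projection does not increase volume, $\Phi(\Gamma+\Lambda)\Phi(\Gamma\cap\Lambda)\le\Phi(\Gamma)\Phi(\Lambda)$. So $\Phi(\Gamma+\Lambda)\le\Phi(\Gamma)$ whenever $\Lambda$ is $\lambda$-bounded. Apply this successively to the summands.

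(ii): The canonical filtration of $\Lambda$ (see \cite{Grayson,RSD}) has projected quotients $s_1L_1,\dots,s_rL_r$, with each $L_i$ stable and $s_1<\dots<s_r$. Boundedness gives $s_r\le\lambda$. The squared covering radius of $\Lambda$ is at most the sum of those of the quotients, so Theorem \ref{T:covering} applies.

(iii): Let $\Lambda\le\Gamma$ minimize $\Phi$; a minimum exists because squared covolumes are positive integers. Then $\Lambda$ is $\lambda$-bounded and $\Gamma/\Lambda$ is torsion-free. Thus $\Gamma/\Lambda$ is identified with the projection $L$ of $\Gamma$ to $\Lambda^\perp$. By minimality, $\det L'\ge\lambda^{\rk L'}$ for all $L'\le L$. Equivalently, the dual lattice $L^*$ is $\lambda^{-1}$-bounded. The characters of $L$ are the vectors in its span modulo $L^*$, so (ii) finishes the proof.
\end{proof}

\section{Proof of the main Theorem}\label{S:proof}

We will show that positive modules have a specification property, by induction on the acting group. The first subsection explains why this suffices. The second handles extensions by $\Z$, which is the main step. The third verifies discreteness of entropy, and the fourth carries out the induction.

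\subsection{Specification and Bernoullicity}
For $A\subseteq M$ finite, $x\in\widehat M$ and $g\in G$, put $|x|_{g,A}=\max_{a\in A}\operatorname{dist}(x(ga),\Z)$.

\begin{defn}
A $\Z(G)$-module $M$ has \emph{specification} if for every finite $A\subseteq M$ and $\eps>0$ there is a pair $(K,\delta)$ with the following property. For all disjoint $(K,\delta)$-invariant sets $T_1,\dots,T_r$ and all $x_1,\dots,x_r\in\widehat M$, there is an $x\in\widehat M$ with
\[\sum_i\sum_{g\in T_i}|x-x_i|_{g,A}\le\eps\sum_i|T_i|.\]
\end{defn}

It is enough to check this for finite subsets $A$ of a generating set. Indeed, if $A'$ lies in the $\Z$-span of $K'A$, then $|x|_{g,A'}$ is at most a constant times $\sum_{s\in K'}|x|_{gs,A}$, and $gK'\subseteq T_i$ for most $g\in T_i$.

\begin{lem}\label{L:permanence}
\begin{enumerate}[(i)]
\item The module $\Z(G)$ has specification. Specification passes to submodules, increasing unions and finite direct sums.
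\item If $H\le G$ and $P$ has specification over $H$, then $\Z(G)\otimes_{\Z(H)}P$ has specification over $G$.
\item If $[G:H]<\infty$ and a $\Z(G)$-module has specification over $H$, then it has specification over $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is immediate, since characters extend from subgroups.

(ii): Take $A\subseteq P$, and let $(K,\delta)$ work over $H$. If $T\subseteq G$ is $(K,\eps\delta)$-invariant, then the pieces $T\cap gH$ which are not $(K,\delta)$-invariant have total size at most $\eps|T|$. The dual of the induced module is a product over the cosets $gH$, so we may glue the remaining pieces in each coset separately.

(iii): Write $G=\bigsqcup_{s\in S}Hs$ and $T'=\{h\in H:hS\subseteq T\}$. If $T$ is sufficiently invariant, then $T'S$ fills almost all of $T$, and $T'$ is as invariant in $H$ as we please. Apply specification over $H$ to the finite set $SA$ and the sets $T_i'$.
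\end{proof}

\begin{prop}\label{P:Bernoulli}
Let $G$ be infinite, and let $M\ne0$ have specification. Then $M$ is positive. If the action on $\widehat M$ is faithful, or if $G$ is torsion-free, then it is Bernoulli.
\end{prop}

\begin{proof}
Fix $A$ and $\eps$, and take the corresponding $(K,\delta)$, with $\delta\le\eps$. For $x\in\widehat M$ define $x^A\in(\T^A)^G$ by $x^A(g)=(x(ga))_{a\in A}$. Let $\mu$ be the law of $x^A$ under Haar measure. Take a random tiling as in Theorem \ref{T:OW} (iv), and an independent Haar random $x_T\in\widehat M$ for each tile $T$. Set $y=x_T^A$ on $T$, and $y=0$ off the tiles. The law $\nu$ of $y$ is a factor of a Bernoulli shift.

Let $F\subseteq G$ be finite. Apply specification to the tiles contained in $F$, choosing the resulting point $x$ measurably. Now add one further independent Haar random point to $x$ and to every $x_T$. This does not change $\nu$ or the differences $x-x_T$, and it makes $x$ Haar distributed. We obtain a coupling of $\mu$ and $\nu$ in which the expected distance between the two configurations, averaged over $F$, is at most $2\eps+o(1)$. Averaging its translates and passing to a limit gives an invariant joining with expected distance at most $2\eps$ at the identity.

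Let $\mathcal P$ be a finite partition of $\T^A$ whose boundaries are null for the marginal of $\mu$. Letting $\eps\to0$, we see that the $\mathcal P$-process of $\mu$ is a $\bar d$-limit of factors of Bernoulli shifts, and hence is one itself. Taking $A=\{a\}$ with $a\neq0$ shows that $M$ is positive. Such processes, along a refining sequence, generate the action, so it is mixing. By \cite{TD}, almost every stabilizer of a nontrivial mixing action equals one finite normal subgroup. Under either hypothesis this subgroup is trivial, and Theorem \ref{T:OW} (ii) applies.
\end{proof}

\subsection{Bounded relations and extensions by $\Z$}\label{S:cyclic}
The aim of this subsection is the following result.

\begin{prop}\label{P:cyclic}
Let $G=N\rtimes\ip t$, and suppose that $\Z(G)$ is a domain. Let $M$ be a finitely generated torsion $\Z(G)$-module, all of whose nonzero submodules have entropy at least some $\gamma>0$. If $M$ has specification over $N$, then it has specification over $G$.
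\end{prop}

Fix such $G$, $M$ and $\gamma$. Let $\varphi\colon G\to\Z$ have kernel $N$ and $\varphi(t)=1$. Choose generators $A=\{a_1,\dots,a_k\}$ of $M$. Let $\sigma\colon\Z(G)^k\to M$ send the basis vector $e_i$ to $a_i$, and put $J=\ker\sigma$. We view $\Z(G)^k$ as the finitely supported functions $G\to\Z^k$, with the Euclidean norm. By the Ore condition there is a nonzero $f\in\Z(G)$ with $fe_i\in J$ for all $i$. We may assume that $\varphi$ has minimum $0$ on $\supp f$. Let $D$ be its maximum there, and put $d=kD$.

We first show that the restrictions of a random relation to large disjoint sets carry little entropy.

\begin{lem}\label{L:little entropy}
For every $\eps>0$ there is a pair $(K,\delta)$ with the following property. Let $E_1,\dots,E_r\subseteq G$ be disjoint and $(K,\delta)$-invariant. Let $v_i\in\Z(G)^k$ be finitely valued random vectors, with $v_i$ supported on $E_i$ and $\sum_iv_i\in J$. Then
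\[\mathrm H(\sigma v_1,\dots,\sigma v_r)\le\eps\sum_i\big(|E_i|+\E\|v_i\|^2\big).\]
\end{lem}

\begin{proof}
Put $h=h(M)<\infty$ and $\theta=\eps/4$. Let $B_R(E)$ be the set of vectors supported on $E$ with entries in $[-R,R]$. By Peters' formula, $\lim_E|E|^{-1}\log|\sigma B_R(E)|$ increases to $h$ with $R$. Fix $R\ge1$ for which this limit exceeds $h-\theta$, and put $\beta=\theta/(2kR^2)$. Fix $R'$ with $k\log\big(1+\sum_{|z|>R'}e^{-\beta z^2}\big)\le\theta$. Choose $(K,\delta)$ so that every $(K,\delta)$-invariant $E$ satisfies
\[\log|\sigma B_R(E)|\ge(h-\theta)|E|,\qquad \log|\sigma B_{R'}(E)|\le(h+\theta)|E|.\]

Let $w$ be a random vector supported on such an $E$. Write $w=w'+w''$, where $w''$ retains the entries of absolute value greater than $R'$. Gibbs' inequality, applied to each entry, gives $\mathrm H(w'')\le\theta|E|+\beta\E\|w\|^2$. Therefore
\begin{equation}\label{E:upper}
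\mathrm H(\sigma w)\le(h+2\theta)|E|+\beta\E\|w\|^2.
\end{equation}

The union $E=\bigcup_iE_i$ is $(K,\delta)$-invariant. Choose a random $\xi\in B_R(E)$, independent of $(v_i)_i$, with $\sigma\xi$ uniform on $\sigma B_R(E)$. Let $\xi_i$ be its restriction to $E_i$, and let $Y=(\sigma(\xi_i+v_i))_i$. The coordinates of $Y$ add up to $\sigma\xi$. Hence
\[\mathrm H(Y)\ge\mathrm H(\sigma\xi)+\mathrm H(Y\mid\xi)\ge(h-\theta)|E|+\mathrm H(\sigma v_1,\dots,\sigma v_r).\]
On the other hand, \eqref{E:upper} gives $\mathrm H(Y)\le\sum_i\big((h+3\theta)|E_i|+\theta\E\|v_i\|^2\big)$. Comparing the two bounds proves the lemma.
\end{proof}

We also need to compare ranks over $\Z$ and over a group ring.

\begin{lem}\label{L:rank}
Suppose that $\Z(H)$ is a domain. Let $\mathcal W$ be a finite subset of a free $\Z(H)$-module, generating a submodule of rank $\rho$. Then the $\Z$-span of $F\mathcal W$ has rank $(\rho+o(1))|F|$ as $F\subseteq H$ becomes more and more invariant.
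\end{lem}

\begin{proof}
Choose a maximal $\Z(H)$-independent subset $\mathcal W_0\subseteq\mathcal W$. Then $F\mathcal W_0$ spans a group of rank $\rho|F|$. For any other $w\in\mathcal W$ there is a $c\ne0$ with $cw\in\Z(H)\mathcal W_0$. For all but $o(|F|)$ elements $\nu\in F$, the element $\nu c$ is supported in $F$ and $\nu cw$ lies in the span of $F\mathcal W_0$. The elements $\nu c$ are linearly independent. So $Fw$ adds only $o(|F|)$ to the rank.
\end{proof}

The key lemma says that a bounded lattice of relations cannot cross wide gaps.

\begin{lem}\label{L:core}
Fix $\lambda\ge\|f\|$ and an integer $b\ge3$. For all sufficiently large $m$ the following holds. Put $q=bm$ and
\[S_s=\{g\in G:sq\le\varphi(g)<sq+q-2m\},\qquad s\in\Z.\]
If $\Lambda\le J$ is a $\lambda$-bounded lattice of finite rank supported in $\bigcup_sS_s$, then $w|_{S_s}\in J$ for all $w\in\Lambda$ and $s\in\Z$.
\end{lem}

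\begin{proof}
Put $C_1=k(5+4C^2\lambda^2)$ and $\eps=\gamma/(2C_1b)$, and let $(K,\delta)$ be given by Lemma \ref{L:little entropy}. Take $m\ge\max(d,1)$ so large that, for every interval $I$ of length $q$, the set $F_0t^I$ is $(K,\delta)$-invariant for all sufficiently invariant $F_0\subseteq N$. Suppose that the conclusion fails for some $\Lambda$.

\emph{Step 1: separating the slabs.} Let $\wt G=G\times\ip\tau$ with $\tau$ of infinite order. Define $\psi\colon\wt G\to\Z$ by $\psi(g\tau^s)=\varphi(g)-sq$, and let $\wt N=\ker\psi$. Then $\wt G=\wt N\rtimes\ip t$. Also $\wt N=N\rtimes\ip{t^q\tau}$ is isomorphic to a subgroup of $G$, so $\Z(\wt N)$ is an Ore domain. Extend $\sigma$ to
\[\wt\sigma\colon\Z(\wt G)^k=\bigoplus_s\tau^s\Z(G)^k\longrightarrow\wt M=\bigoplus_s\tau^sM.\]
Let $\wt J$ be the submodule of all $\sum_s\tau^sv_s$ with $\sum_sv_s\in J$. The lattice
\[W=\Big\{\sum_s\tau^s\,w|_{S_s}:w\in\Lambda\Big\}\le\wt J\]
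is isometric to $\Lambda$, and it is supported in $\psi^{-1}([0,q-2m))$. By assumption, $L=\Z(\wt G)\wt\sigma(W)$ is nonzero.

Take a nonzero $z\in L$, with highest term $\tau^{s_0}z_0$. Apply Lemma \ref{L:increments} to $\wt G=G\rtimes\ip\tau$ and $Q_1=\Z(G)z$. Taking the coefficient of $\tau^{s_0+n}$ maps $Q_{n+1}/Q_n$ onto $\Z(G)z_0$. Hence $h_{\wt G}(L)\ge\gamma$. We will reach a contradiction by showing that $h_{\wt G}(L)\le\gamma/2$.

\emph{Step 2: overlapping blocks.} Fix a basis $w_1,\dots,w_l$ of $W$ and an integer $p\ge1$. For $0\le u<p$, put $I_u=[um,um+q)$. Let $U_u$ be the $\Z(\wt N)$-module generated by the following elements:
\begin{enumerate}[(a)]
\item $t^jw_i$, for $um\le j<(u+2)m$;
\item $t^jfe_i$, for $[j,j+D]\subseteq I_u$.
\end{enumerate}
It lies in $\wt J$ and is supported in $\psi^{-1}(I_u)$. Let $U=\bigoplus_uU_u$, an orthogonal direct sum. Let $Z\le U$ be the $\Z(\wt N)$-module generated by the elements (b) of each summand, together with:
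\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item $t^jw_i$ in the summand $u$, minus $t^jw_i$ in the summand $u+1$, for $u<p-1$ and $(u+1)m\le j<(u+2)m$.
\end{enumerate}
The map $\Sigma\colon U\to\wt M$ given by $\Sigma((v_u)_u)=\sum_u\wt\sigma(v_u)$ vanishes on $Z$.

We claim that $U/Z$ has rank at most $d$, whatever $p$ is. Let $M^0=(\Z(\wt G)/\Z(\wt G)f)^k$. Since $\Z(\wt N)$ is a domain, the largest and the smallest value of $\psi$ on the support are additive under products. So the quotient of $U_u$ by the submodule generated by (b) embeds in $M^0$. Tensoring $M^0$ with the division ring of fractions of $\Z(\wt N)$ gives a vector space of dimension $d$, on which $t$ acts as a semilinear bijection. The span of the images of $W,tW,\dots,t^{j-1}W$ grows strictly with $j$ until it is $t$-invariant, and this happens by $j=d$. Since $m\ge d$, any $m$ or more consecutive translates of $W$ span the same subspace $V$. After tensoring, $U/Z$ is therefore the quotient of $V^p$ by the relations (c). These identify each copy of $V$ with the next, which proves the claim.

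\emph{Step 3: passing to lattices.} Let $F=F_0(t^q\tau)^{[0,r)}\subseteq\wt N$, where $r$ is large and then $F_0\subseteq N$ is very invariant. Such sets are as invariant in $\wt N$ as we please. Choose a finite $K_0\subseteq\wt N$ so that, for each $u$, the generators of $U_u$ are supported in $K_0t^{I_u}$. Put $F^\circ=\{\nu\in F:\nu K_0\subseteq F\}$, which differs from $F$ by $o(|F|)$ elements. Let $Z_F\le U_F$ be the $\Z$-spans of the $F^\circ$-translates of the listed generators of $Z$ and of $U$. By Lemma \ref{L:rank} and Step 2, for $F$ sufficiently invariant,
\begin{equation}\label{E:corank}
\rk U_F-\rk Z_F\le(d+1)|F|.
\end{equation}

The $u$-th component of an element of $U_F$ is supported in $Ft^{I_u}$. So $\rk U_F\le\Delta^2$, where $\Delta^2=pkq|F|$. The lattice $Z_F$ is a sum of isometric copies of $\sqrt2\,W$ and of $\Z fe_i$. By Lemma \ref{L:lattice} it is $2\lambda$-bounded, and its covering radius is at most $2C\lambda\Delta$.

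We have $Ft^{I_u}=\bigsqcup_{0\le s<r}\tau^sF_0t^{sq+I_u}$. For fixed $u$, the sets $F_0t^{sq+I_u}\subseteq G$ are disjoint and $(K,\delta)$-invariant. Since $U_u\le\wt J$, Lemma \ref{L:little entropy} applies to the $u$-th component of any finitely valued random $v\in U_F$. Summing over $u$ gives
\begin{equation}\label{E:block}
\mathrm H(\Sigma v)\le\sum_u\mathrm H(\wt\sigma v_u)\le\eps\big(pq|F|+\E\|v\|^2\big).
\end{equation}

\emph{Step 4: counting.} Fix $R\ge1$. Put $E_R=\{\sum_ic_i\wt\sigma(w_i):c_i\in\Z,\ |c_i|\le R\}$ and $R_0=R\sum_i\|w_i\|_1$, and consider
\[S=\sum_{g\in F^\circ t^{[0,pm)}}gE_R.\]
Assign the terms with $g\in F^\circ t^{[um,(u+1)m)}$ to the summand $u$. This writes each $z\in S$ as $\Sigma v(z)$, where $v(z)\in U_F$ has entries of absolute value at most $R_0$. In particular $\|v(z)\|\le R_0\Delta$.

Project the vectors $v(z)$ to the orthogonal complement of $Z_F$ in the span of $U_F$. By \eqref{E:corank}, the projections are covered by at most $(1+2R_0)^{(d+1)|F|}$ balls of radius $\Delta$. Let $S'\subseteq S$ correspond to the most populous ball, and fix $z'\in S'$. For $z\in S'$, subtract from $v(z)-v(z')$ a nearest point of $Z_F$. This gives $v'(z)\in U_F$ with
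\[\Sigma v'(z)=z-z',\qquad \|v'(z)\|^2\le(4+4C^2\lambda^2)\Delta^2.\]
Taking $z$ uniform in $S'$ and applying \eqref{E:block} gives $\log|S'|\le\eps C_1pq|F|$. Therefore
\[\frac{\log|S|}{pm|F|}\le\eps C_1b+\frac{(d+1)\log(1+2R_0)}{pm}.\]

Let $p\to\infty$, choosing $F$ sufficiently invariant for each $p$. The sets $F^\circ t^{[0,pm)}$ become more and more invariant in $\wt G$, while $R_0$ does not depend on $p$. Since $R$ was arbitrary, Peters' formula gives $h_{\wt G}(L)\le\eps C_1b=\gamma/2$. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cyclic}]
Fix $\eps>0$. Choose $b\ge3$ with $2/b<\eps$, and $\lambda\ge\|f\|$ with $Ck/\lambda\le\eps$. Take $m$, $q$ and $S_s$ from Lemma \ref{L:core}, and put $n=q-2m$.

We first glue across the gaps. Let $E\subseteq\bigcup_sS_s$ be finite, and let $y_s\in\widehat M$ for $s\in\Z$. We claim that some $x\in\widehat M$ satisfies
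\begin{equation}\label{E:glue}
\sum_s\sum_{g\in E\cap S_s}|x-y_s|_{g,A}\le\eps|E|.
\end{equation}
Let $\Gamma=J\cap(\Z^k)^E$, and let $\Lambda\le\Gamma$ be given by Lemma \ref{L:lattice} (iii). The character $y(w)=\sum_sy_s(\sigma(w|_{S_s}))$ of $(\Z^k)^E$ vanishes on $\Lambda$, by Lemma \ref{L:core}. So $y-\ip{u,\cdot}$ vanishes on $\Gamma$ for some $u\in(\R^k)^E$ with $\|u\|\le C\sqrt{k|E|}/\lambda$. It thus defines a character of the subgroup $\sigma((\Z^k)^E)$ of $M$, which extends to some $x\in\widehat M$. The left side of \eqref{E:glue} is at most $\|u\|_1\le Ck|E|/\lambda$, as claimed.

We now glue within the slabs. Let $(K_N,\delta_N)$ witness specification over $N$ for the set $t^{[0,n)}A$ and $\eps$. For a finite $T\subseteq G$ put
\[T^s=\{\nu\in N:t^{sq}\nu t^{[0,n)}\subseteq T\},\]
and call $T^s$ \emph{good} if it is $(K_N,\delta_N)$-invariant. Suppose that $T$ is sufficiently invariant. Then $\{g:gt^{[0,n)}\subseteq T\}$ fills almost all of $T$, and $\varphi$ is almost equidistributed modulo $q$ on it. As in Lemma \ref{L:permanence} (ii), its intersections with cosets of $N$ which fail to be $(K_N,\delta_N)$-invariant have negligible total size. Since $n/q>1-\eps$, the sets $t^{sq}T^st^{[0,n)}\subseteq T\cap S_s$ with $T^s$ good cover at least $(1-\eps)|T|$ points.

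Let $T_1,\dots,T_r$ be disjoint sets which are this invariant, and let $x_1,\dots,x_r\in\widehat M$. For each $s$, apply specification over $N$ to the good sets $T_i^s$ and the points $t^{-sq}x_i$, and translate the result by $t^{sq}$. This gives $y_s\in\widehat M$ for which the average of $|y_s-x_i|_{g,A}$, over all good $T_i^s$ and $g\in t^{sq}T_i^st^{[0,n)}$, is at most $\eps$. Apply \eqref{E:glue} to the union $E$ of these sets over all $s$. The resulting $x$ satisfies $\sum_i\sum_{g\in T_i}|x-x_i|_{g,A}\le3\eps\sum_i|T_i|$.
\end{proof}

\subsection{Discreteness of entropy}\label{S:discrete}
Let $\gamma_G(M)$ be the infimum of the nonzero entropies of subquotients of $M$, with $\inf\varnothing=\infty$. Thus $G$ has discrete entropy when $\Z(G)$ is a domain and $\gamma_G(\Z(G)/\Z(G)f)>0$ for all $f\neq0$. By additivity, $\gamma_G(M)=\min(\gamma_G(M'),\gamma_G(M/M'))$ for $M'\le M$. So in this case $\gamma_G(M)>0$ for every finitely generated torsion module $M$. Discrete entropy passes to subgroups, since induction is exact and preserves entropy.

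If $h(M)<\infty$, define the \emph{length} of $M$ to be the supremum of the number of strict increases of $h$ along a chain of submodules. It is subadditive in extensions.

\begin{lem}\label{L:length}
\begin{enumerate}[(i)]
\item If $h(M)<\infty$, then $\gamma_G(M)>0$ if and only if $M$ has finite length.
\item Let $G=\bigcup_iG_i$ be an increasing union and $0\ne f\in\Z(G_1)$, and suppose that $\Z(G)$ is a domain. Put $M=\Z(G)/\Z(G)f$ and $M_i=\Z(G_i)/\Z(G_i)f$. Then $\gamma_G(M)=\inf_i\gamma_{G_i}(M_i)$, and the length of $M$ is the supremum of the lengths of the $M_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i): The length is at most $h(M)/\gamma_G(M)$. Conversely, take a finite chain from $0$ to $M$ which realizes the length. If $S$ is one of its successive quotients, then every subquotient of $S$ has entropy $0$ or $h(S)$, since otherwise we could refine the chain. So $\gamma_G(M)$ is the least nonzero $h(S)$.

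(ii): The entropies along a finite chain of submodules of $M$ can be approximated along a chain of finitely generated submodules. Such a chain is induced from a chain in some $M_i$. Conversely, any chain in $M_i$ induces a chain in $M$ with the same entropies.
\end{proof}

\begin{lem}\label{L:discrete step}
Let $G=N\rtimes\ip t$, with $\Z(G)$ a domain. Let $f=\sum_{j=0}^Dt^jf_j$, with $f_j\in\Z(N)$ and $f_0,f_D\ne0$. Put $M=\Z(G)/\Z(G)f$, and suppose that $\gamma=\gamma_N(\Z(N)/\Z(N)f_D)>0$. Then every $\Z(G)$-subquotient of $M$ which is torsion over $\Z(N)$ has entropy either $0$ or at least $\gamma$. Consequently $\gamma_G(M)>0$, and $\gamma_G(M)\ge\gamma$ if $D=0$.
\end{lem}

\begin{proof}
Let $B$ and $M^+$ be the images in $M$ of $\sum_{0\le j<D}t^j\Z(N)$ and $\sum_{j\ge0}t^j\Z(N)$. Filtering by degree exhibits $M^+/B$ as an increasing union of iterated extensions of quotients of twists of $\Z(N)/\Z(N)f_D$. Hence $\gamma_N(M^+/B)\ge\gamma$.

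Let $Q=M'/M''$ be torsion over $\Z(N)$. We may assume that $M'$ is finitely generated. After multiplying the generators by a power of $t$, it is generated by a finitely generated $\Z(N)$-submodule $M_1'\le M^+$. Put $M_n'=\sum_{0\le j<n}t^jM_1'$. Let $Q_n$ and $B_n$ be the images of $M_n'$ and $M_n'\cap B$ in $Q$.

The union of the $B_n$ is a torsion submodule of a quotient of $B$. Factoring out a free submodule of full rank from that quotient embeds the union in a finitely generated torsion module. So it has finite entropy, and $h_N(B_{n+1}/B_n)\to0$. Now $Q_{n+1}/Q_n$ has the submodule $(B_{n+1}+Q_n)/Q_n$, which is a quotient of $B_{n+1}/B_n$. The remaining quotient is a subquotient of $M^+/B$. Thus $h_N(Q_{n+1}/Q_n)$ lies within $o(1)$ of $\{0\}\cup[\gamma,\infty)$, and Lemma \ref{L:increments} gives the first assertion.

Finally, $M$ has rank $D$ over $\Z(N)$. In any chain, at most $D$ of the successive quotients fail to be torsion over $\Z(N)$. So $M$ has length at most $D+h(M)/\gamma$. If $D=0$, then all subquotients are torsion.
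\end{proof}

\begin{prop}\label{P:discrete}
The group $H$ in Theorem \ref{T:main} is torsion-free, elementary amenable, and has discrete entropy.
\end{prop}

\begin{proof}
The first two properties are clear, and they imply that $\Z(H)$ is a domain \cite{KLM}. We show by induction on $\beta$ that $H_\beta$ has discrete entropy. The case $\beta=0$ is Proposition \ref{P:Kummer} in the appendix, and the successor case is Lemma \ref{L:discrete step}. If $\beta$ is a limit ordinal, then a nonzero $f\in\Z(H_\beta)$ lies in $\Z(H_{\beta_0})$ for some $\beta_0<\beta$. The number $\gamma_{H_\eta}(\Z(H_\eta)/\Z(H_\eta)f)$ is positive for $\eta=\beta_0$. It does not drop as $\eta$ increases: use Lemma \ref{L:discrete step} with $D=0$ at successors, and Lemma \ref{L:length} (ii) at limits.
\end{proof}

\subsection{The induction}

\begin{thm}\label{T:spec}
If $G$ is torsion-free, elementary amenable, and has discrete entropy, then every positive $\Z(G)$-module has specification.
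\end{thm}

\begin{proof}
Countable elementary amenable groups are obtained from the trivial group by transfinitely many increasing unions, extensions by $\Z$, and extensions by finite groups \cite{KLM}. The hypotheses pass to subgroups, and the conclusion is obvious for the trivial group. So it suffices to treat each of the three operations. Recall that a positive module is positive over every subgroup. Extensions by finite groups are thus covered by Lemma \ref{L:permanence} (iii).

For the other two operations, we first reduce to finitely generated torsion modules. By Lemma \ref{L:permanence} (i) we may assume that $M$ is finitely generated. Let $M_t$ be its torsion submodule. Choose a submodule $P$ of full rank which is maximal subject to $P\cap M_t=0$. Then $M$ embeds in $M/P\oplus M/M_t$. The second summand embeds in a free module, so it has specification. The first is finitely generated and torsion. It is positive because, by maximality, each of its nonzero submodules contains a copy of a nonzero submodule of $M_t$. We may therefore assume that $M$ is finitely generated, torsion and positive. In particular $\gamma_G(M)>0$.

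If $G=N\rtimes\ip t$, then $M$ has specification over $N$ by induction, and every nonzero submodule has entropy at least $\gamma_G(M)$. So Proposition \ref{P:cyclic} applies.

Suppose that $G=\bigcup_iG_i$ is an increasing union, with $G$ nontrivial. Write $M=\Z(G)^k/J$, and put $J_i=\Z(G)(J\cap\Z(G_i)^k)$. The module $M_i=\Z(G)^k/J_i$ is induced from a $\Z(G_i)$-submodule of $M$. By induction and Lemma \ref{L:permanence} (ii) it has specification, so it is positive by Proposition \ref{P:Bernoulli}. Fix $i_0$ so large that $M_{i_0}$ is torsion. Then $h(J_i/J_{i_0})$ increases to $h(J/J_{i_0})<\infty$, so $h(J/J_i)\to0$. For $i\ge i_0$, the module $J/J_i$ is a subquotient of $M_{i_0}$, and $\gamma_G(M_{i_0})>0$. So $h(J/J_i)=0$ for large $i$. As $J/J_i\le M_i$ and $M_i$ is positive, $J=J_i$. Thus $M=M_i$ has specification.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:criterion} and \ref{T:main}]
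In the setting of Theorem \ref{T:criterion}, the dual module of a CPE action is positive over the given finite index subgroup. By Theorem \ref{T:spec} and Lemma \ref{L:permanence} (iii), it has specification over $G$. Now apply Proposition \ref{P:Bernoulli}. Theorem \ref{T:main} follows from this, Proposition \ref{P:discrete}, and the fact that Bernoulli actions are CPE.
\end{proof}

\section{Sample Applications}\label{S:applications}

By \cite{OW}, the Bernoulli actions we obtain are classified by their entropy. For $X_f$ with $f\ne0$ and $\Z(G)$ a domain, this entropy is $\log\det_{L(G)}(f)$, the logarithm of the Fuglede--Kadison determinant \cite{LiThom}.

\subsection{The torsion-free case}

\begin{example}\label{E:metabelian}
Every virtually torsion-free, abelian-by-polycyclic group satisfies the hypothesis of Theorem \ref{T:main}. Indeed, some finite index subgroup has a torsion-free abelian normal subgroup with poly-$\Z$ quotient. This includes $BS(1,n)$ and $\Z\wr\Z$.
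\end{example}

\begin{example}
A countable free abelian group has an ascending series with factors $\Z$. So Theorem \ref{T:main} applies to free solvable groups, whose derived series have free abelian factors. It also applies to $H\wr H'$ when $H$ has a series as in that theorem and $H'$ has one which starts from the trivial group. To see this, refine the series $\bigoplus_{H'}H_\beta$ of the base group and then continue through $H'$. Thus groups such as $BS(1,2)\wr(\Z\wr\Z)$ are covered.
\end{example}

\begin{proof}[Proof of Theorem \ref{T:orderable}]
By orderability, $\Z(G)$ and all the rings $\F_p(G)$ are domains. Suppose that $M=\Z(G)/\Z(G)f$ is positive and nonzero. By Proposition \ref{P:Bernoulli} it suffices to prove specification, and by Lemma \ref{L:permanence} (ii) we may assume that $G=\ip{\supp f}$. The given homomorphism is nontrivial, since otherwise $f$ would be a unit. So after translating $f$ we have $G=N\rtimes\ip t$ and $f=\sum_{j=0}^Dt^jf_j$, where $f_0\ne0$ and $f_D=c\nu$ with $0\neq c\in\Z$ and $\nu\in N$.

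Every nonzero submodule of $\F_p(N)$ contains a copy of $\F_p(N)$, so $\gamma_N(\F_p(N))=\log p$. Hence $\gamma_N(\Z(N)/\Z(N)f_D)\ge\log2$, and $\gamma_G(M)>0$ by Lemma \ref{L:discrete step}.

Since $f$ is nonzero modulo every prime, $M$ is torsion-free as an abelian group. Let $P_n$ be the image of $\sum_{0\le j<n}t^j\Z(N)$ in $M$. Then $P_D\cong\Z(N)^D$, and $cP_{n+1}\subseteq P_n$ for $n\ge D$. So each $P_n$ embeds in a free $\Z(N)$-module. As $M=\bigcup_nt^{-n}P_{2n}$, it has specification over $N$. Proposition \ref{P:cyclic} completes the proof.
\end{proof}

\begin{example}
Let $G=N\rtimes\ip t$ be left-orderable and amenable, and let $f=t-c$ with $0\ne c\in\Z(N)$. By the preceding proof, $M=\Z(G)/\Z(G)f$ is torsion-free of rank one over $\Z(N)$. So each proper quotient of $M$ is torsion over $\Z(N)$, and has entropy zero by Lemma \ref{L:discrete step} with $\gamma=\infty$. Thus all nonzero submodules have entropy $h(M)$. We conclude that $X_{t-c}$ is Bernoulli if and only if $\det_{L(G)}(t-c)>1$. This applies, for instance, to the left-orderable group of intermediate growth considered in \cite{Hayes}.
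\end{example}

\subsection{Groups with large torsion subgroups}
The converse direction of Theorem \ref{T:metabelian} comes from nesting first order Reed--Muller codes.

\begin{prop}\label{P:torsion}
If $G$ contains an infinite elementary abelian $p$-group, then $G$ has a faithful CPE algebraic action which is not Bernoulli.
\end{prop}

\begin{proof}
Inside the given subgroup we choose $H_j=V_1\oplus\dots\oplus V_j$ with $V_i\cong\F_p^{k_i}$, and $H_j$-invariant subspaces $K_j\le C_j\le\F_p^{H_j}$. Write $Q_j=C_j/K_j$. Start from $K_0=0$ and $C_0=\F_p$. View $\F_p^{H_{j+1}}$ as the space of maps $V_{j+1}\to\F_p^{H_j}$. Let $C_{j+1}$ consist of the maps $V_{j+1}\to C_j$ which are affine modulo $K_j$, and let $K_{j+1}$ consist of those which are constant modulo $K_j$. Then $Q_{j+1}\cong\operatorname{Hom}(V_{j+1},Q_j)$. Take $k_{j+1}$ so large that a uniformly random element of this space is surjective with probability at least $1-2^{-j-2}$.

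Let $d_j$ be the average normalized Hamming distance from a point of $C_j$ to $K_j$, so that $d_0\ge1/2$. If $c\in C_{j+1}$ has surjective linear part and $c'\in K_{j+1}$, then the values of $c-c'$ are equidistributed in $Q_j$. Hence $d_{j+1}\ge(1-2^{-j-2})d_j$, and $d_j\ge1/4$ for all $j$. Also $\dim Q_j/|H_j|=\prod_{i\le j}k_ip^{-k_i}\to0$.

Let $X\le\F_p^G$ consist of the $x$ with $(x(gh))_{h\in H_j}\in C_j$ for all $g$ and $j$. For fixed $j$, let $Y_j$ consist of the $x$ with $(x(gh))_{h\in H_j}\in K_j$ for all $g$. Then $Y_j\le Y_{j+1}\le X$, and the restriction of $Y_{j+1}$ to $H_j$ is all of $C_j$. Both $X$ and $Y_j$ are products over the cosets of $\bigcup_iH_i$. It follows that $\bigcup_jY_j$ is dense in $X$, so $m_{Y_j}\to m_X$ weak$^*$. The entropies converge too, since that of $Y_j$ is $\log|K_j|/|H_j|$ and that of $X$ is at most $\log|C_j|/|H_j|$. However, $\bar d(m_{Y_j},m_X)\ge d_j\ge1/4$.

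The measure $m_{Y_j}$ is independent over the cosets of $H_j$, so it is a factor of a Bernoulli shift. A nontrivial character of $X$ is nontrivial on some $Y_j$, so it generates a submodule of positive entropy. Thus the faithful action on $X\times\F_p^G$ is CPE, by Theorem \ref{T:entropy} (iii). It is not Bernoulli, by Theorem \ref{T:OW} (iii) applied to the Haar measures of $Y_j\times\F_p^G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:metabelian}]
If $G$ is virtually torsion-free, apply Example \ref{E:metabelian}. Suppose it is not. Let $A$ be an abelian normal subgroup with $G/A$ polycyclic, and let $A_t$ be its torsion subgroup. By theorems of Hall, Jategaonkar and Roseblade, $A$ is a Noetherian $\Z(G/A)$-module and $G$ is residually finite (see \cite{LR}). If $A_t$ were finite, then some finite index subgroup would meet $A_t$ trivially and have torsion-free image in $G/A$, and so would be torsion-free. Hence $A_t$ is infinite. It has finite exponent because $A$ is Noetherian. So it contains an infinite elementary abelian $p$-group, and Proposition \ref{P:torsion} applies.
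\end{proof}

\section{Closing Remarks}\label{S:closing}

We have not settled the question for all torsion-free solvable groups. By Theorem \ref{T:criterion}, that would follow from a purely algebraic statement.

\begin{conj}
Every countable torsion-free elementary amenable group has discrete entropy.
\end{conj}

Extensions by $\Z$ preserve discrete entropy, by Lemma \ref{L:discrete step}. The difficulty is that a fixed $f$ might split into more and more pieces of positive entropy as roots of group elements are adjoined. Appendix \ref{S:Kummer} rules this out for abelian groups. We do not know how to rule it out for all torsion-free nilpotent groups that are not finitely generated. For amenable groups which are not elementary, Proposition \ref{P:cyclic} is still available, but we have no well-founded induction beyond the situation of Theorem \ref{T:orderable}.

\appendix
\section{Discrete entropy for torsion-free abelian groups}\label{S:Kummer}

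The following is a version of classical results of Capelli, Ritt and Gourin on factoring a polynomial after extracting roots of its variables.

\begin{prop}\label{P:Kummer}
Every countable torsion-free abelian group $A$ has discrete entropy.
\end{prop}

\begin{proof}
Let $0\ne f\in\Z(A)$ and $A_0=\ip{\supp f}$. The ring $\Z(A_0)$ is a unique factorization domain. By subadditivity of length, it suffices to show that $\Z(A)/(P)$ has finite length for each irreducible $P\in\Z(A_0)$ such that $\Z(A_0)/(P)$ has positive entropy. By Lemma \ref{L:length}, it suffices to bound the length of $\Z(A_1)/(P)$ uniformly over finitely generated $A_1\supseteq A_0$.

If $Q\in\Z(A_1)$ is irreducible, then $\Z(A_1)/(Q)$ is a domain. Each nonzero submodule contains a copy of the whole module, so the length is at most one. We must therefore bound the number $r$ of irreducible factors $Q_1,\dots,Q_r$ of $P$ in $\Z(A_1)$. Adjoining free variables preserves irreducibility, so we may assume that $[A_1:A_0]<\infty$. If $P$ is a rational prime up to a unit, then $r=1$. Otherwise the fraction field $k$ of $\Z(A_0)/(P)$ has characteristic zero. The fraction fields $k_i$ of $\Z(A_1)/(Q_i)$ are extensions of $k$, and
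\[\sum_{i=1}^r[k_i:k]=[A_1:A_0].\]

No $a\in A_0\setminus\{1\}$ is a root of unity in $k$. Otherwise $P$ would divide some $a^n-1$, and $\Z(A_0)/(a^n-1)$ has entropy zero. So $A_1$ embeds in $k_i^\times$ modulo roots of unity. Let $B\le k^\times$ consist of the elements which have a power in $A_0$. These are units in the normalization of the finitely generated domain $\Z(A_0)/(P)$, so $B$ is finitely generated \cite[Chapter 2]{Lang}. Put $e=[B:A_0]<\infty$, and let $w$ be the number of roots of unity in $k$.

Work in an algebraic closure of $k_i$, and let $k'$ be obtained from $k$ by adjoining all roots of unity. Suppose that $a\in A_1\cap k'$, with $a^n\in A_0$. Then the binomial $T^n-a^n$ has abelian Galois group over $k$. By Schinzel's theorem \cite[Theorem 2]{Schinzel}, this forces $(a^n)^w=c^n$ for some $c\in k^\times$. So $a^w$ is a root of unity times the element $c$ of $B$, and hence $a^{we}\in A_0$. Therefore $[A_1\cap k':A_0]\le(we)^{\rk A_0}$. Kummer theory over $k'$ now gives
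\[[k_i:k]\ge[k'(A_1):k']=[A_1:A_1\cap k']\ge\frac{[A_1:A_0]}{(we)^{\rk A_0}}.\]
Thus $r\le(we)^{\rk A_0}$, which does not depend on $A_1$.
\end{proof}

\end{document}
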